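\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Int}{int}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Braiding links and cobordisms in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every $n\ge1$, a compact oriented properly embedded codimension two submanifold of $S^{n+2}\times[0,1]$ is smoothly isotopic to a braided cobordism, and that its boundary can be held fixed if it is already braided. The case $n=1$ is a theorem of Hughes. The same argument gives Alexander's theorem in all dimensions: every closed oriented $n$-manifold in $S^{n+2}$ is smoothly isotopic to a closed braid with only simple ramification points. This was known for $n\le2$, and in a piecewise linear form for $n=3$.
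\end{abstract}

\maketitle

\section{Introduction}

Alexander \cite{Alexander} proved that every oriented link in $S^3$ can be moved so that it winds monotonically around an axis. The complement of the axis is $S^1\times\C$, and the conclusion is that the link covers $S^1$. In this form the statement has an analogue in every dimension. The complement of a great circle in $S^{n+2}$ is $S^n\times\C$, and one asks whether a closed oriented $n$-manifold in $S^{n+2}$ can be isotoped so that its projection to $S^n$ is a branched covering.

For surfaces much is known. Rudolph \cite{Rudolph} braided ribbon surfaces in the 4-ball, and Viro and Kamada braided closed surfaces (see \cite{Kamada,KamadaBook}). Hughes \cite{Hughes} proved the relative statement: an oriented link cobordism in $S^3\times[0,1]$ is isotopic to one whose regular levels are closed braids, and the isotopy can fix the boundary when the boundary is braided. His proof uses movies of link diagrams and Morton's proof of Markov's theorem.

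In higher dimensions, braided embeddings were constructed by Hilden, Lozano and Montesinos \cite{HLM} and by Carter and Kamada \cite{CK}. Etnyre and Furukawa \cite{EF} asked whether a \emph{given} embedding in $S^{n+2}$ can be isotoped to a braided one. The closest result we know of is Kolay's \cite{Kolay}, who showed that it can for $n\le3$ in the piecewise linear category. A different, diagrammatic kind of braiding for 3-manifolds in $S^5$ appears in \cite{ABKNP}. To our knowledge the smooth question was open for all $n\ge3$.

We remove the restriction on the dimension from both the relative and the absolute theorems. For us a \emph{closed braid} in $S^{n+2}$ is the regular zero set in $S^n\times\C$ of a polynomial $z^d+e_1(x)z^{d-1}+\dots+e_d(x)$ with smooth coefficients. A \emph{braided cobordism} has a Morse height function whose regular levels are closed braids; the full definition is in Section~\ref{sec:closed}.

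\begin{theorem}\label{thm:main}
Let $n\ge1$, and let $W\subset S^{n+2}\times[0,1]$ be a compact oriented $(n+1)$-manifold, smoothly and properly embedded. Then $W$ is smoothly isotopic to a braided cobordism. If both ends of $W$ are closed braids, the isotopy can be taken rel $\partial W$.
\end{theorem}

For closed submanifolds we also control the singularities of the projection.

\begin{theorem}\label{thm:closed}
Let $n\ge1$. Every closed oriented smooth $n$-manifold $M\subset S^{n+2}$ is smoothly isotopic to a closed braid whose projection to $S^n$ is modeled on $(z,x')\mapsto(z^2,x')$ at each critical point. The critical set is a closed $(n-2)$-manifold which the projection immerses in $S^n$. If $n\le3$, this immersion can be taken to be an embedding.
\end{theorem}

The braided surfaces with caps of \cite{Hughes} extend in the same way.

\begin{corollary}\label{cor:caps}
Let $m\ge2$. Every compact oriented properly embedded $m$-manifold $S\subset D^m\times D^2$ is isotopic to a braided manifold with caps. If $\partial S$ is a closed braid, the isotopy can be taken rel $\partial S$.
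\end{corollary}

Theorem~\ref{thm:closed} answers the question of Etnyre and Furukawa in all dimensions if the branch set is allowed to cross itself. They concentrate on embedded branch sets. In that stricter form we answer the question for $n=3$, and we leave it open for $n\ge4$. The case $n=3$ is the one needed for their application \cite[Theorem 1.27]{EF}, which now shows that every embedding of a closed oriented 3-manifold in the standard contact $S^5$ is isotopic to a contact embedding. The restriction to simple ramification in Theorem~\ref{thm:closed} cannot be imposed in the relative part of Theorem~\ref{thm:main}, even if the boundary satisfies it (Remark~\ref{rem:sharp}).

As in \cite{Alexander,KamadaBook,Kolay}, we divide the negatively oriented part of the submanifold into small pieces and throw them across the axis. The difficulty is to make the division smoothly while leaving each piece an unobstructed path. We first arrange that the negative part is bounded by folds. This uses the compression theorem \cite{RS}, applied one stratum at a time (compare \cite{RS3,Szucs}), and a corrugation modeled on that of Eliashberg and Mishachev \cite{EM}. We then cut it along hypersurfaces, at the cost of new ramification, keeping the pieces side by side. The general idea of passing from folded maps to ramified coverings is one we associate with Gromov \cite{Gromov}, and the description of braids by polynomials is classical \cite{Hansen}.

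Section~\ref{sec:defs} contains the definitions and preliminaries. The three results above are proved in Section~\ref{sec:proof}.

\section{Braided submanifolds in codimension two}\label{sec:defs}

\subsection{Braiding over a base}
We work in the smooth category. Let $X$ be an oriented $m$-manifold, let $\pi:X\times\C\to X$ be the projection, and write $z=a+ib$ for the coordinate on $\C$. We regard $b$ as height: one point is \emph{directly above} another if it has the same $\pi$ and $a$, and larger $b$.

Let $V\subset X\times\C$ be an oriented $m$-dimensional submanifold which is closed as a subset. A \emph{defining function} for $V$ on an open set is a submersion to $\C$ whose zero set there is $V$, and which induces the normal orientation of $V$. We say that $V$ is \emph{braided at} $p=(x,z)$ if it has a defining function $f$ near $p$ which is holomorphic in $z$, and $f(x,\cdot)$ vanishes to finite order at $p$. This order is the \emph{index} of $p$. The braided points form an open subset of $V$.

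The points of index one are exactly those where $\pi|_V$ is an orientation-preserving local diffeomorphism. At points of higher index, called \emph{ramification points}, $T_pV$ contains the fiber $\C$. By Weierstrass preparation with smooth parameters, $f$ is locally a nowhere zero multiple of a monic polynomial in $z$. This polynomial is determined by $V$, since its roots are simple over the regular values of $\pi|_V$. Points of index two are called \emph{simple}. Near such a point $V=\{(z-s(x))^2=\phi(x)\}$ with $\phi$ a submersion, so $\pi|_V$ is modeled on $(z,x')\mapsto(z^2,x')$.

\begin{lemma}\label{lem:def}
Suppose that $V$ has trivial normal bundle and is braided along a closed set $A\subset V$. Then $V$ has a defining function $f$ on a neighborhood of $V$ which is holomorphic in $z$ near $A$. If $L\subset A$ is compact, an arbitrarily small perturbation of $f$ near $L$, keeping this property, makes $0$ a regular value of $(f,\partial_zf,\dots,\partial_z^kf)$ near $L$ for all $k\le m$.
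\end{lemma}

\begin{proof}
A braided point has arbitrarily small compact neighborhoods $Q\times D$, with $D$ a disk, such that $V$ misses $Q\times\partial D$. Take a bump function supported in $\Int Q$, pull it back to $Q\times D$, and extend by zero. Near $V$ the result is smooth and locally constant in $z$. We call it a \emph{sheet bump}.

The local holomorphic defining functions are multiples of one another, so they give a complex structure on the normal bundle near $A$. Extend it over $V$, and choose a defining function $f_0$ with $df_0$ complex linear on the normal bundle. Choose a locally finite family of sheet bumps $\rho_i$, $i\ge1$, with positive sum on $A$, so that near the support of $\rho_i$ there is a holomorphic defining function $f_i$ with $\operatorname{Re}(df_i/df_0)>0$ along $V$. Let $\rho_0\ge0$ vanish near $A$ and be positive at the points of $V$ where all the other $\rho_i$ vanish. Then $f=\sum_{i\ge0}\rho_if_i$ is as required.

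For the last statement, add $\sum\rho_iq_i(z)$, where the $\rho_i$ are now finitely many sheet bumps covering $L$ and the $q_i$ are polynomials of degree at most $m$. Parametric transversality gives the claim for almost all small $q_i$.
\end{proof}

If $\iota:Y\to X$ is a local diffeomorphism and $s:Y\to\C$ is smooth, then $(y,z)\mapsto(\iota(y),s(y)+z)$ is a local diffeomorphism. On an open set where it is injective we call $(y,z)$ \emph{adapted coordinates}. They preserve the fibers, their complex structure, and the fields $\partial_a,\partial_b$. A submanifold $R$ on which $\pi$ is an immersion has a neighborhood with adapted coordinates in which $R\subset Y\times\{0\}$. One takes for $Y$ a neighborhood of the zero section in the normal bundle of $\pi|_R$.

\subsection{Closed braids and braided cobordisms}\label{sec:closed}
Write
\[
S^{n+2}=\{(v,w)\in\R^{n+1}\times\C:|v|^2+|w|^2=1\},
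\]
and call $U=\{v=0\}$ the \emph{axis}. We identify $S^{n+2}\setminus U$ with $S^n\times\C$ by $x=v/|v|$ and $z=w/|v|$. A \emph{closed braid} is a closed oriented $n$-manifold in $S^n\times\C$, possibly empty, which is braided at every point. Multiplying the local polynomials gives the description in the introduction. For $n=1$ there are no ramification points, and we recover the classical notion.

Let $t$ be the coordinate on $[0,1]$. A compact oriented properly embedded $(n+1)$-manifold $W\subset S^{n+2}\times[0,1]$ is a \emph{braided cobordism} if
\begin{enumerate}
\item $t|_W$ is a Morse function;
\item $W$ is braided over $S^n\times[0,1]$ at every point outside $U\times[0,1]$;
\item $W$ meets $U\times[0,1]$ in finitely many interior points, and near each it has the form $\{\arg w=\theta_0,\ t=t_0+c|v|^2\}$ with $c\ne0$.
\end{enumerate}
Levels of $W$, including its two ends, are oriented by restricting the normal orientation. Each regular level of a braided cobordism is then a closed braid. In particular, for $n=1$ these are braided cobordisms in the sense of \cite{Hughes}.

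\subsection{Folds and caps}
Suppose $\partial X=\emptyset$. We call $V$ \emph{admissible} if its normal bundle is trivial, $b$ is bounded above on it, and the set $V_-$ of points where it is not braided is compact. An admissible $V$ is \emph{folded} if $V_-$ is an $m$-manifold with boundary and
\begin{enumerate}
\item[(F1)] $\pi|_V$ is an orientation-reversing local diffeomorphism on $\Int V_-$, and is modeled on the fold $(r,x')\mapsto(r^2,x')$ along $\partial V_-$;
\item[(F2)] at no point of $\partial V_-$ is $-\partial_b$ a tangent vector to $V$ pointing into $\Int V_-$.
\end{enumerate}
We then call $V_-$ the \emph{negative part}. Near $\partial V_-$ each point has a \emph{mirror}, the nearby point on the other side of the fold with the same projection.

A compact properly embedded $S\subset D^m\times\Int D^2$ is a \emph{braided manifold with caps} if it is braided outside finitely many disjoint closed balls in $\Int S$, each of which satisfies (F1) and is mapped injectively by $\pi$.

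The Euler class of the normal bundle of an oriented codimension two submanifold is the restriction of its dual class in the ambient manifold. Hence all the submanifolds in Theorems~\ref{thm:main} and~\ref{thm:closed} and Corollary~\ref{cor:caps} have trivial normal bundle.

\subsection{The compression theorem}
We use the local and relative form of the multi-compression theorem of Rourke and Sanderson \cite[Theorem 4.5 and its addenda]{RS}; see also \cite[Theorem 1]{Szucs}.

\begin{theorem}[Rourke--Sanderson]\label{thm:RS}
Let $R\subset Q\times\R^k$ be a submanifold with $\dim R<\dim Q$. Let $\xi_1,\dots,\xi_k$ be pointwise independent sections of its normal bundle which agree with the coordinate fields of $\R^k$ outside a compact set $L\subset R$. Then there is an ambient isotopy, supported in any given neighborhood of $L$, whose final map carries the $\xi_i$ to the coordinate fields, as sections of the normal bundle of the image of $R$.
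\end{theorem}

\section{Braiding links and cobordisms}\label{sec:proof}

Until Section~\ref{sec:axis}, $X$ is any oriented $m$-manifold without boundary, and isotopies have compact support in $X\times\C$. Objects keep their names after an isotopy.

\subsection{Braiding around ramification points}
We would like $\partial_b$ to be nowhere tangent to $V$. This is impossible if there are ramification points on the part of $V$ that is to stay fixed. We therefore extend the ramification set over the rest of $V$ and braid a neighborhood of it.

\begin{prop}\label{prop:compress}
An admissible $V$ can be isotoped so that $\partial_b$ is not tangent to $V$ at any point of $V_-$. If $V$ is compact, $\partial_b$ can be made nowhere tangent to $V$.
\end{prop}

\begin{proof}
The compact case is Theorem~\ref{thm:RS} with $Q=X\times\R$ and $k=1$.

In general, choose a compact codimension zero submanifold $K\subset V$ with $V_-\subset\Int K$, and put $A=V\setminus\Int K$. Let $c_0$ be the function given by Lemma~\ref{lem:def} with $L=\partial K$; the perturbation there moves $V$ by a small isotopy. For $1\le j\le m$, extend $\partial_z^jc_0$ from a neighborhood of $A$ to a function $c_j$ on a neighborhood of $V$. For generic extensions, $0$ is a regular value of each $\mathbf c_k=(c_0,\dots,c_k)$ near $K$. Put $R_k=\mathbf c_k^{-1}(0)$, and consider the condition
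\begin{quote}
$(*)_k$\quad near $A\cup R_k$ the manifold $V$ is braided, $c_0$ is holomorphic in $z$, and $c_j=\partial_z^jc_0$ for $j\le k$.
\end{quote}
For dimension reasons $R_m$ misses $K$, so $(*)_m$ holds. We pass from $(*)_{k+1}$ to $(*)_k$, for $k\ge1$, by isotopies which are fixed near $A\cup R_{k+1}$ and carry the functions $c_j$ along.

The set $R=R_k\setminus(A\cup R_{k+1})$ is a manifold of dimension $m-2k<m$. Define independent sections $\xi,\xi'$ of its normal bundle by
\[
d\mathbf c_k(\xi)=(0,\dots,0,c_{k+1}),\qquad d\mathbf c_k(\xi')=(0,\dots,0,ic_{k+1}).
\]
By $(*)_{k+1}$ they equal $\partial_a,\partial_b$ outside a compact subset of $R$. By Theorem~\ref{thm:RS} with $Q=X$, we may assume they do so everywhere. Then $\pi|_R$ is an immersion, and
\begin{equation}\label{eq:jet}
\partial_{\bar z}c_j=0,\qquad\partial_zc_j=c_{j+1}\qquad\text{along }R,\quad 0\le j\le k.
\end{equation}
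Take adapted coordinates with $R\subset Y\times\{0\}$. Let $L'\subset R$ be compact, with the conditions of $(*)_{k+1}$ holding near $R\setminus L'$. Let $\chi$ be a compactly supported function on $Y$ equal to $1$ near $L'$, and set
\[
g=(1-\chi(y))\,c_0+\chi(y)\sum_{j=0}^{k+1}c_j(y,0)\frac{z^j}{j!}.
\]
Near $R$ this is holomorphic in $z$, and $\partial_z^jg=c_j$ on $\{z=0\}$ for $j\le k+1$. Together with \eqref{eq:jet}, this shows that the submersions $\mathbf g=(g,\partial_zg,\dots,\partial_z^kg)$ and $\mathbf c_k$ have the same 1-jet along $R$. They agree where $\chi$ vanishes. By uniqueness of tubular neighborhoods, an isotopy fixing $R$ and supported near a compact part of it carries $\mathbf c_k$ to $\mathbf g$ near $R$. Since $\partial_z^{k+1}g\ne0$ on $R$, condition $(*)_k$ now holds.

Once $(*)_1$ holds, define a normal field $\xi'$ on $V\setminus(A\cup R_1)$ by $dc_0(\xi')=ic_1$. It equals $\partial_b$ outside a compact set. Straighten it using Theorem~\ref{thm:RS} with $Q=X\times\R$. Then $\partial_b$ can be tangent to $V$ only on $A\cup R_1$, where $V$ is braided.
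\end{proof}

\subsection{Two planar models}
All further ramification will come from two maps of plane domains. Call $z_0$ a \emph{square point} of a map from a domain in $\C$ to $\R^2$ if near $z_0$ the map is $z\mapsto\Phi((z-z_0)^2)$, with $\Phi$ a real affine isomorphism. There the graph has the equation $(z-z_0)^2=\Phi^{-1}(x_1,x_2)$. So if $\pi$ preserves orientation at the nearby points of the graph, the graph has a simple ramification point.

For the first model let
\[
\kappa(a,b)=(-b-3a^2,\ ab+2a^3).
\]
Its graph is given by $a^3+x_1a+x_2=0$ and $b=-(3a^2+x_1)$. Thus $\kappa$ is Whitney's cusp map. It is singular along $b=0$, and maps $\{b\ge0\}$ homeomorphically onto $\Lambda=\{4x_1^3+27x_2^2\le0\}$.

For the second let $0<c<\eta$. Let $\zeta:[-\eta,\eta]\to[-\eta,\eta]$ be the identity near the endpoints, with exactly two critical points $\pm c$, both nondegenerate, and $\zeta(\pm c)=\mp c$. Let $\Omega_1,\Omega_2\subset\C$ be the quadrants $\{a\le-c,\ b\ge0\}$ and $\{a\ge c,\ b\ge0\}$, with their corners rounded slightly and convexly. Let $\Lambda_1,\Lambda_2$ be the parts $\{x_1\le c\}$ and $\{x_1\ge-c\}$ of the rectangle $[-\eta,\eta]\times[0,\eta^2]$, with the corners $(c,0)$ and $(-c,0)$ respectively rounded slightly.

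\begin{lemma}\label{lem:planar}
\textup{(a)} Let $D\subset\R^2$ be a round disk centered at $0$. There is a map $\kappa':\kappa^{-1}(D)\to D$, equal to $\kappa$ near the boundary, whose only singularities are a fold along $b=0$ and one square point in $\{b<0\}$.

\textup{(b)} There is a map $G:[-\eta,\eta]^2\to[-\eta,\eta]\times[0,\eta^2]$, equal to $(\zeta(a),b^2)$ near the top side and to $(a,b^2)$ near the other three sides, whose only singularities are folds along the $\partial\Omega_i$ and one square point outside $\Omega_1\cup\Omega_2$. It maps the part of $\Omega_i$ in the square homeomorphically onto $\Lambda_i$.
\end{lemma}

\begin{proof}
In each case we build an abstract disk $F$ over the target, and then identify it with the source.

(a) The set $\kappa^{-1}(D)$ is a disk meeting $\{b=0\}$ in an arc, because $\kappa$ is weighted homogeneous and $\kappa^{-1}(0)=0$. Enlarge $\Lambda\cap D$ near the origin to a region $\Lambda'$, cut from $D$ by a smooth arc and containing $0$ in its interior. Glue a positive and a negative copy of $\Lambda'$ along this arc. This gives a disk mapping to $D$ with one fold. Now slit the positive copy of $\Lambda'$, and a further copy of $D$, along $\{x_1\le0,\ x_2=0\}$, and reglue them crosswise. The result $F$ is a disk mapping to $D$ with one fold arc and one twofold branch point. Its boundary runs once around $\partial D$, with one zigzag across $\Lambda\cap\partial D$, just as the boundary of $\kappa^{-1}(D)$ does.

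(b) Glue a positive and a negative copy of $\Lambda_i$ along the arc formed by its bottom side, its rounded corner and its side $x_1=\pm c$. Slit the two positive copies along $\{0\}\times[\eta^2/2,\eta^2]$ and reglue crosswise, obtaining a disk $F$. Over a horizontal line near the top of the rectangle, $F$ has two arcs. One passes from the positive copy of $\Lambda_1$ to that of $\Lambda_2$ without turning. The other runs along the negative copy of $\Lambda_1$ to $x_1=c$, returns through the slit to $x_1=-c$, and leaves along the negative copy of $\Lambda_2$. These match the maps prescribed near the bottom and the top of the square. Over the left and right sides $F$ is a single fold, as prescribed.

In both cases, matching sheets identifies a collar of the boundary of the source with a collar of $\partial F$, compatibly with the maps to the target. The identification is smooth across the folds, since on both surfaces a signed square root of an equation for the fold image is a smooth coordinate. Extend it to a diffeomorphism of disks. Systems of disjoint arcs in a disk with the same ends are isotopic, so we may assume the fold arcs are the prescribed ones. Finally let $\omega$ be a coordinate at the branch point of $F$ in which the map is $\omega^2$, up to translation. After a local isotopy the diffeomorphism is $\omega=z-z_0$ or $\omega=\overline{z-z_0}$ there, which gives a square point.
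\end{proof}

\subsection{Reduction to folds}
Lemma~\ref{lem:planar}(a) trades a cusp for a ramification point when the middle one of its three sheets is negative. We first arrange that every cusp is of this kind.

\begin{prop}\label{prop:fold}
Every admissible $V$ is isotopic to a folded submanifold. If $V$ is compact, all ramification points of the latter can be taken to be simple.
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:compress}; in the compact case no ramification points remain. On an open neighborhood $V_0$ of $V_-$ in $V$, the map $(\pi,a)$ is a co-oriented codimension one immersion into $X\times\R$. Thicken $V_0$ to a hypersurface $\Sigma\subset X\times\C$ transverse to $\partial_b$, with $\Sigma\cap V=V_0$. Then $(x,a)$ are local coordinates on $\Sigma$, and a prime will denote $\partial/\partial a$ in them. Write $V_0$ as the regular zero set of $h_0:\Sigma\to\R$, with the sign chosen so that $V_-=V_0\cap\{h_0'\le0\}$.

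The critical points of $a|_{V_0}$ are the points where $d_xh_0=0$, and $h_0'\ne0$ there. Shrink $V_0$ to exclude those with $h_0'>0$. After a small perturbation the others are finite in number and have rational critical values. Near each of them we may take $h_0=g(x)-a$. Choose a compactly supported $\lambda:\Sigma\to[0,\infty)$, equal to $2$ near these points, with $\lambda+h_0'>0$ on $V_0$. Put
\[
h_\tau=h_0-\tau\eps\lambda\sin(a/\eps),\qquad0\le\tau\le1,
\]
where $1/(2\pi\eps)$ is a large common multiple of the denominators of the critical values.

We claim that $0$ is a regular value of every $h_\tau$. Its zeros lie within $O(\eps)$ of $V_0$. Away from fixed small neighborhoods of the critical points, $d_xh_\tau=d_xh_0+O(\eps)$ is therefore nonzero at these zeros. Near a critical point $(x_0,a_0)$, the derivative $d_xh_\tau=dg$ vanishes only at $x=x_0$. There $h_\tau=-\eps(\theta+2\tau\sin\theta)$, with $\theta=(a-a_0)/\eps$. This vanishes only at $\theta=0$, where $h_\tau'\ne0$. The claim follows, and the zero sets form an isotopy.

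For $h=h_1$ we have, on the support of $\lambda$,
\begin{gather*}
h'=h_0'-\lambda\cos(a/\eps)+O(\eps),\\
\eps h''=\lambda\sin(a/\eps)+O(\eps),\qquad \eps^2h'''=\lambda\cos(a/\eps)+O(\eps).
\end{gather*}
At a point where $h=h'=h''=0$ it follows that $\lambda=|h_0'|+O(\eps)$. Since $\lambda+h_0'$ has a positive lower bound there, independent of small $\eps$, so does $h_0'$. Hence $\eps^2h'''=h_0'+O(\eps)>0$. Thus
\begin{equation}\label{eq:cusp}
h=h'=h''=0\quad\Longrightarrow\quad h'''>0.
\end{equation}
This persists under small perturbations. By jet transversality we may therefore assume in addition that $0$ is a regular value of $(h,h')$ and of $(h,h',h'')$. Now $V$ satisfies (F1) and (F2) except along the closed $(m-2)$-manifold $C=\{h=h'=h''=0\}$.

By \eqref{eq:cusp}, $\pi|_C$ is an immersion. Take adapted coordinates with $C\subset Y\times\{0\}$. By the Malgrange preparation theorem, near each point of $C$ a positive multiple of $h$ is a monic cubic in $a$. A partition of unity on $Y$ gives one such multiple near all of $C$. After translating $a$ it is $a^3+x_1(y)a+x_2(y)$. By transversality $(x_1,x_2)$ is a submersion with zero set $C$, and identifies a neighborhood of $C$ in $Y$ with the product of $C$ and a disk.

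On $V$, the functions $b$ and $-(3a^2+x_1)$ both vanish along $C$. Make them equal near $C$ by a $C^0$-small change of $b$. This is an isotopy because $(\pi,a)$ is an immersion there. Near $C$, the manifold $V$ is now the product of $C$ with the graph of $\kappa$. For a small disk $D$, replace $\kappa$ by the map $\kappa'$ of Lemma~\ref{lem:planar}(a). The graphs of $(1-\tau)\kappa+\tau\kappa'$ provide an isotopy. In the altered region the negative part is $\{b\ge0\}$, so (F2) holds, and the new ramification points are simple.
\end{proof}

\subsection{Lids}
A \emph{box} is an open set of the form $B=Y\times I\times J$ in adapted coordinates $(y,a,b)$, where $I$ and $J$ are open intervals. A \emph{lid} in $B$ is a submanifold
\[
B\cap\{a=\alpha,\ (b-\beta)^2=\sigma(y)\},
\]
oriented so that its negative part is $\{b\ge\beta\}$. Here $\alpha\in I$, the function $\sigma:Y\to\R$ has $0$ as a regular value, the \emph{base} $\{\sigma\ge0\}$ is compact, and $[\beta,\beta+\sqrt{\max\sigma}]\subset J$. The lower sheet may leave through the bottom of the box.

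\begin{lemma}\label{lem:raise}
Let $V$ be folded, and let $B$ be a box with $\sup_{V\cap B}b<\sup J$. Let $N_1,\dots,N_k\subset B$ be disjoint unions of components of $V_-$. Suppose that
\begin{enumerate}
\item each $N_i$ projects injectively to $Y$;
\item no point of $V\cap B$ is directly above a point of any $N_i$;
\item $a(p)<a(p')$ whenever $p\in N_i$ and $p'\in N_j$ lie over the same $y$, and $i<j$.
\end{enumerate}
Let $\alpha_1<\dots<\alpha_k$ lie in $I$. Then there are $T\in J$ and an isotopy of $V$ in $B$, changing only the coordinate $z$ of points near the $N_i$, after which $V$ is folded and $V\cap B\cap\{b>T\}$ consists of $k$ lids, the $i$th lying in $\{a=\alpha_i\}$ and having negative part $N_i$.
\end{lemma}

\begin{proof}
Choose two-sided collars of the $\partial N_i$ in $V$, with a coordinate $r\in[-\eta,\eta]$ which is positive on $\Int N_i$ and is negated by the mirror map. Let $N_i^+$ be the union of $N_i$ and its collar. Extend $r$ over the rest of $N_i$ with values in $[\eta,2\eta]$. Then $r^2$ descends to a smooth function on the projection of $N_i$.

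For small $\eta$, condition (3) holds for the $N_i^+$. Moreover, if $p'\in V\cap B$ is directly above $p\in N_i^+$, then $p'$ lies in $N_i$ and is the mirror of $p$. To see this, take a sequence of such pairs as $\eta\to0$. The bound on $b$ gives a subsequence converging in $B$, and by (2) both points have the same limit in $N_i$. So they are eventually mirrors, and by (2) the upper one is the one in $N_i$.

Choose $\beta$ and $\eps>0$ with $\sup_{V\cap B}b<\beta-\eps\eta$ and $\beta+2\eps\eta<\sup J$. Let $\chi(r)\in[0,1]$ vanish near $r=-\eta$ and equal $1$ for $r\ge-\eta/2$. On the $N_i^+$ replace $b$ by
\[
b_\tau=b+\tau\chi(r)(\beta+\eps r-b),\qquad0\le\tau\le1.
\]
No point descends. If a moving point $p$ has a point $p'$ directly above it, then $p'$ is its mirror, and
\[
b_\tau(p')-b_\tau(p)\ge(1-\tau)(b(p')-b(p))+2\tau\eps r(p')>0.
\]
So no collisions occur. If $da(\partial_r)=0$ at a fold point, then $db(\partial_r)>0$ by (F2), and hence $db_\tau(\partial_r)>0$. So we have an isotopy of embeddings.

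At its end, the part of $V\cap B$ above $T_0=\beta-\eps\eta/2$ is $\{r>-\eta/2\}$. On it $b=\beta+\eps r$, so $(y,b)$ embeds each of its $k$ pieces. Put $T=\beta-\eps\eta/4$, and let $\psi(b)\in[0,1]$ vanish near $(-\infty,T_0]$ and equal $1$ for $b\ge T$. On the $i$th piece replace $a$ by $a+\tau\psi(b)(\alpha_i-a)$. By (3) the pieces stay disjoint, and at $\tau=1$ their parts above $T$ are lids.
\end{proof}

\begin{lemma}\label{lem:box}
Let $V$ be folded, and let $N$ be a union of components of $V_-$. After an isotopy as in Lemma~\ref{lem:raise}, there is a box $B$ with $J$ bounded such that $V\cap B$ is a lid with negative part $N$. If $\pi|_N$ is injective, $Y$ can be taken to be an open subset of $X$.
\end{lemma}

\begin{proof}
Give $N$ the smooth structure in which $r^2$ is a collar coordinate, and attach an open collar to obtain $Y$. Then $\pi|_N$ extends to a local diffeomorphism $\iota:Y\to X$. If $\pi|_N$ is injective and the collar is short, $\iota$ is injective. Extend $z|_N$ to a continuous function $s_0:Y\to\C$.

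If $\delta$ and the collar are small, the tube $\{(y,z):|z-s_0(y)|<3\delta\}$ embeds in $X\times\C$. It meets $V$ only in $N$ and in points $p$ near $\partial N$ lying over the same $y$ as their mirrors $p'\in N$. By (F2), the direction of $z(p)-z(p')$ is bounded away from $i$. Take $\delta'\ll\delta$ and a smooth $s$ with $|s-s_0|<\delta'$. In the resulting adapted coordinates, the box $Y\times(-\delta',\delta')\times(-\delta,\delta)$ contains $N$, and $b\le\delta/2$ on its intersection with $V$. Apply Lemma~\ref{lem:raise} with $k=1$, and keep the part of the box above $T$.
\end{proof}

\subsection{Cutting lids}
Given a box $Y\times I\times J$ and an open interval $I'\subset I$, we say that a lid \emph{crowns} $I'$ if it is the whole intersection of $V$ with $Y\times I'\times(T,\sup J)$, for some $T\in J$. The next lemma divides one lid into two which lie side by side, so that the division can be repeated.

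\begin{lemma}\label{lem:cut}
Let $V$ be folded, and let $V\cap B$ be a lid with base $Z$. Let $u:Y\to\R$ have $0$ as a regular value on $Z$ and on $\partial Z$. Let $I_1<I_2$ be disjoint open subintervals of $I$. After an isotopy supported in $B$, the manifold $V$ is folded and $V_-\cap B$ is the negative part of two lids crowning $I_1$ and $I_2$. Their bases lie in arbitrarily small neighborhoods of $Z\cap\{u\le0\}$ and $Z\cap\{u\ge0\}$ respectively, and are diffeomorphic to these sets with corners rounded. All ramification points in $B$ are simple.
\end{lemma}

\begin{proof}
Translate so that $\alpha=\beta=0$, and scale $u$ so that $u(Z)\subset I$. Shear the lid from $a=0$ to $a=\chi(b)u(y)$, where $\chi(b)\in[0,1]$ equals $1$ near $[0,\infty)$ and vanishes near the bottom of $J$. For small $\eta$, the part of the lid in $\{b\ge-\eta\}$ is now $\{a=u,\ b^2=\sigma\}$.

Let $H=Z\cap\{u=0\}$. Identify $Z\cap\{|u|\le\eta\}$ with $H\times[-\eta,\eta]$, with second coordinate $u$, so that $\sigma$ is independent of $u$ near $\partial Z$. For small $\eta$, the function $\sigma$ is the coordinate of a collar $\partial H\times[0,\eta^2]$ in $H$. Let $H_0$ be the closure of the complement of this collar. The part of the lid in $\{|a|\le\eta,\ b\ge-\eta\}$ consists of two pieces:
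\begin{enumerate}
\item $\partial H\times[-\eta,\eta]^2$, with coordinates $(a,b)$ on the square and $(u,\sigma)=(a,b^2)$;
\item $H_0\times[-\eta,\eta]$, with coordinate $a$ on the interval, $u=a$, and $b\ge\eta$.
\end{enumerate}
We keep the coordinate $z$ of every point and change its projection. On the first piece use $(u,\sigma)=G(a,b)$, from Lemma~\ref{lem:planar}(b), keeping the $\partial H$ coordinate. On the second use $u=\zeta(a)$, keeping the $H_0$ coordinate. These formulas fit together, and fit with the rest of $V$.

The linear homotopy in $(u,\sigma)$ from the old map to the new one is an isotopy. Indeed, at every time the value of $z$ tells whether a point lies in the first piece, the second, or neither. A point of the first piece is recovered smoothly from $z$ and its $\partial H$ coordinate, and a point of the second from $a$ and its $H_0$ coordinate.

The ramification points in $B$ now form a copy of $\partial H$, and are simple. The negative part is $N_1\sqcup N_2$, where $N_i=V\cap B\cap\{z\in\Omega_i\}$. The set $N_1$ projects injectively onto $Z\cap\{u\le c\}$, and $N_2$ onto $Z\cap\{u\ge-c\}$, in both cases with corners rounded.

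Each $\Omega_i$ is carried into itself by upward translation. This gives (F2). It also shows that a point of $V\cap B$ directly above a point of $N_i$ would lie in $N_i$, contrary to injectivity. Finally, $a<0$ on $N_1$ and $a>0$ on $N_2$. So Lemma~\ref{lem:raise} applies, with $\alpha_i\in I_i$.
\end{proof}

\begin{lemma}\label{lem:balls}
Let $V$, $B$ and $Z$ be as in Lemma~\ref{lem:cut}. Let $Y_1,\dots,Y_k$ be open sets covering $Z$, and let $I_1<\dots<I_k$ be disjoint open subintervals of $I$. After an isotopy supported in $B$, creating only simple ramification points, $V$ is folded and $V_-\cap B$ is the negative part of finitely many lids crowning disjoint intervals. For each lid there is a $j$ such that its base is a ball in $Y_j$ and its interval lies in $I_j$.
\end{lemma}

\begin{proof}
Choose $u$ as in Lemma~\ref{lem:cut} with $Z\cap\{u\le0\}\subset Y_1$ and $Z\cap\{u\ge0\}\subset Y_2\cup\dots\cup Y_k$. Apply that lemma with $I_1$ and an interval containing $I_2,\dots,I_k$. Repeat in the box of the second lid. Discarding empty lids, we obtain lids crowning the $I_j$ with bases in the $Y_j$.

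Now take a handle decomposition of one of these bases. If it has more than one handle, the attaching region of the last handle gives a properly embedded separating hypersurface, which is empty in the case of a $0$-handle. After rounding corners, its two sides are a ball and a manifold with one handle fewer. Cut along it by Lemma~\ref{lem:cut}, staying within $Y_j$ and $I_j$, and induct on the number of handles.
\end{proof}

\begin{prop}\label{prop:top}
Let $V$ be folded. Each of the following can be achieved by an isotopy which ends at a folded submanifold and creates only simple ramification points.

\textup{(a)} Every component of $V_-$ is a ball on which $\pi$ is injective.

\textup{(b)} A given component $N$ of $V_-$ on which $\pi$ is injective is replaced by finitely many balls, and for some $T>0$ the set $V\cap\{b>T\}$ is a union of lids in $X\times\R\times(T,\infty)$, at distinct values of $a$, whose negative parts are these balls. The isotopy fixes $V$ near the other components of $V_-$.
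\end{prop}

\begin{proof}
For (a), apply Lemma~\ref{lem:box} to $V_-$, and then Lemma~\ref{lem:balls} with sets $Y_j$ on which $\iota$ is injective.

For (b), apply Lemma~\ref{lem:box} to $N$, with $Y\subset X$, and use the adapted coordinates of the box on all of $Y\times\C$. A folded submanifold meets each fiber in a discrete set. So for each $y$ in the base of the lid there is an $\alpha\in I$ such that the ray $\{y\}\times\{\alpha\}\times[\sup J,\infty)$ misses $V$. Since $V$ is closed and bounded above in height, the same holds for all nearby $(y,\alpha)$. By compactness there are finitely many open sets $Y_j$ covering the base, and open intervals $I_j\subset I$, with
\[
V\cap\bigl(Y_j\times I_j\times[\sup J,\infty)\bigr)=\emptyset.
\]
Shrink the $I_j$ to be disjoint, number them in order, and apply Lemma~\ref{lem:balls}.

No point of $V$ is now directly above any of the resulting negative balls. Inside the box this holds because each lid crowns its interval, and above the box it holds by the displayed equation. The order of the intervals orders the balls in every fiber. Apply Lemma~\ref{lem:raise} to the box $X\times\C$, with its original coordinates, taking $\beta$ large.
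\end{proof}

\subsection{Passing lids across the axis}\label{sec:axis}
We now treat two cases together. In the \emph{closed case}, $X=S^n$ and $V=M$ is compact. In the \emph{cobordism case}, $X=S^n\times(0,1)$ and $V=W\cap(X\times\C)$. Here we assume that $W$ is a product of closed braids with an interval near its boundary, and satisfies condition (3) of Section~\ref{sec:closed}, with $\pi$ preserving orientation near the axis.

In the cobordism case we can always move the points of $W$ on the axis into $\{\operatorname{Im}w<0\}$. To do so, apply to $\arg w$ a diffeomorphism of the circle which depends on $|v|$, is independent of $|v|$ near $v=0$, and is the identity outside a small neighborhood of the axis. This does not change $\pi|_V$, and moves no ramification points or points of $V_-$. Afterwards $b$ is bounded above, so $V$ is admissible.

\begin{lemma}\label{lem:flip}
In either case, suppose $V$ is as in the conclusion of Proposition~\ref{prop:top}\textup{(b)}. Then the negative balls in $\{b>T\}$ can be removed by an isotopy in $S^{n+2}$, respectively $S^{n+2}\times(0,1)$, which moves only the lids. No ramification points or unbraided points are created. In the cobordism case the new points on the axis satisfy \textup{(3)}, and in the closed case there are none.
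\end{lemma}

\begin{proof}
Choose $T'>T$ below the folds of the lids. Move the $i$th lid from $a=\alpha_i$ to $a=\alpha_i\psi(b)$, where $\psi>0$, $\psi=1$ near $T$, and $\psi(b)=b$ for $b\ge T'$. Above $T'$ the lids now lie in distinct hypersurfaces $\{\arg z=\theta_i\}$. The closure of $\{\arg z=\theta_i,\ b\ge T'\}$ in $S^{n+2}$ is a smooth ball
\[
\Delta_i=\{\arg w=\theta_i,\ |v|\le r_i\},
\]
on which $x=v/|v|$ and $b$ is a decreasing function of $|v|$. The $\Delta_i$ are disjoint. Each $\Delta_i$, or $\Delta_i\times[0,1]$ in the cobordism case, meets our manifold only in its own lid. We work inside one of them. Let $D=\{\sigma\ge0\}$ be the base of the lid.

In the closed case let $E=\{|v|\le\eps\}$. In the cobordism case choose $0<t_1<t_2<1$ with $D\subset S^n\times(t_1,t_2)$, and let
\[
E=\{t_1\le t\le t_2,\ |v|^2\le\varphi(t)\}.
\]
Here $0<\varphi\le\eps^2$ on $(t_1,t_2)$, $\varphi=\eps^2$ near the $t$-values of $D$, and near each $t_j$ the function $\varphi$ is linear and vanishes at $t_j$. For small $\eps$, the set $E$ is a ball disjoint from the lid. Away from the axis $\pi|_{\partial E}$ is a local diffeomorphism. In the cobordism case $\partial E$ meets the axis at two points, both as in (3).

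For small $\delta$, the set $D'=\{\sigma\ge\delta\}$ is a ball. Join $E$ to the upper sheet of the lid by the radial segments over $D'$. The union of $E$ and these segments is a ball with corners. It meets our manifold exactly in the disk of the upper sheet over $D'$, which lies in its boundary. Push this disk across the ball, and round the corners.

Over the collar $\partial D\times\{-\delta\le\sigma\le2\delta\}$, the result is the product of $\partial D$ with a single arc in the $(\sigma,b)$-plane. The arc follows the lower branch of the parabola from $\sigma=2\delta$ to the fold, and the upper branch back to $\sigma=\delta$. It then rises to the level of $\partial E$ and continues to $\sigma=-\delta$. Within the strip $\{-\delta\le\sigma\le2\delta,\ b>T'\}$, isotope it, fixing neighborhoods of its ends, to a graph over the $\sigma$-axis.

Now $\pi$ is a local diffeomorphism on the whole altered part, away from the axis. It preserves orientation, since every point of this part is joined to the lower sheet of the lid by a path in this part which misses the axis.
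\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
By general position $M$ misses the axis, and so is admissible. Apply Proposition~\ref{prop:fold} and Proposition~\ref{prop:top}(a). Then Proposition~\ref{prop:top}(b), followed by Lemma~\ref{lem:flip}, removes one component of the negative part and leaves the others unchanged. Repeating this gives a closed braid with only simple ramification points.

By the local model, the ramification set $R$ is a closed $(n-2)$-manifold and $\pi|_R$ is an immersion. Perturb a holomorphic defining function by constant multiples of small sheet bumps covering $R$. These perturbations move distinct branches of $\pi(R)$ independently in the normal directions. If $n\le3$, then $2(n-2)<n$, so a generic small perturbation makes $\pi|_R$ injective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:closed}, applied to the two ends, it suffices to prove the relative statement. Make $W$ a product near its boundary and transverse to $U\times[0,1]$. Near each of the finitely many intersection points $W$ is a graph over the coordinate $v$, and a local isotopy of this graph gives it the form (3). The two signs of $c$ give opposite orientations to $\pi$ on the punctured graph, so we can choose the sign for which $\pi$ preserves orientation.

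We are now in the cobordism case. Remove the negative part as in the previous proof, moving the axis points into $\{\operatorname{Im}w<0\}$ at the start and after each use of Lemma~\ref{lem:flip}. This gives conditions (2) and (3), and leaves a neighborhood of $\partial W$ fixed.

It remains to make $t$ a Morse function. Put $m=n+1$. The critical points on the axis are nondegenerate. The others form a compact set $L\subset V$ of ramification points, and after small perturbations they stay near $L$. By Lemma~\ref{lem:def} we may assume that near $L$ the points of index at least three form a manifold $R_2$ of dimension $m-4$. The simple points form a manifold $R$ of dimension $m-2$, immersed by $\pi$.

Let $\tilde t:X\to\R$ be a generic small compactly supported perturbation of $t$. Near $L$, the function $\tilde t\circ\pi$ restricts to a Morse function on $R$. Moreover $\tilde t\circ\pi|_V$ has no critical point in $R_2$. Indeed $d(\pi|_V)$ has rank $m-2$ there, so such a point would satisfy $m-2$ independent conditions on a manifold of dimension $m-4$. At a critical point in $R$, use coordinates in which $\pi(z,x')=(z^2,x')$. The Hessian is the direct sum of the Hessian along $R$ and a form $\operatorname{Re}(\gamma z^2)$, where $\gamma\ne0$ because $d\tilde t\ne0$. So it is nondegenerate.

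Finally replace the coordinate $t$ by $t+\chi(z)(\tilde t-t)$, where $\chi$ has compact support and equals $1$ near the $z$-coordinates of all ramification points. This is a diffeomorphism close to the identity. Near the ramification points it is induced by a diffeomorphism of $X$, and elsewhere being braided is stable under small perturbations. The image of $W$ is a braided cobordism.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:caps}]
By Theorem~\ref{thm:closed} and a rescaling of $z$, we may assume that $\partial S$ is a closed braid in $S^{m-1}\times\Int D^2$. Make $S$ a product near its boundary. Then $\Int S$ is admissible over $X=\Int D^m$. Propositions~\ref{prop:fold} and~\ref{prop:top}(a) give an isotopy $S_\tau$ in $D^m\times\C$, fixed near the boundary, to the required form. Choose $\lambda:D^m\to(0,1]$ equal to $1$ near $\partial D^m$ and small over the support of the isotopy. The map $(x,z)\mapsto(x,\lambda(x)z)$ preserves braided points and caps, and carries every $S_\tau$ into $D^m\times\Int D^2$. There the image of $S_0$ is isotopic to $S_0$ rel boundary.
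\end{proof}

\begin{remark}\label{rem:sharp}
Ramification points of higher index cannot be avoided in the relative part of Theorem~\ref{thm:main}. Regard $S^3$ as the unit sphere in $\C^2$, and let $M\subset S^3\times\C$ be the zero set of $P=z^3+x_1z+x_2$. By weighted homogeneity this is a closed braid diffeomorphic to $S^3$. Its ramification points are simple. They form the circle $R_0=M\cap\{x_1=-3z^2\}$, which projects injectively onto a trefoil. We claim that every braided cobordism $W$ from the empty set to $M$ has a point of index at least three.

Otherwise the ramification set $R$ of $W$ would be a compact surface with boundary $R_0$. It is orientable, since its normal bundle in $W$ is the fiber $\C$. Lemma~\ref{lem:def} gives a defining function $f$ for $W$ away from the axis which is holomorphic in $z$, and $\partial_z^2f$ is nowhere zero on $R$. Its winding number along $R_0=\partial R$ must then vanish. But near $M$ we have $f=eP$ with $e$ nowhere zero, so $\partial_z^2f=6ez$ on $R_0$. The factor $e$ has winding number zero because $M$ is simply connected, and $z$ has winding number $\pm1$. This is a contradiction.
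\end{remark}

\end{document}
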